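\documentclass{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FFF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Algebraic hyperbolicity of hypersurfaces of nearly linear degree in positive characteristic}
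\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the degree of a curve on a general hypersurface in terms of its genus, in every characteristic. Riedl and Woolf showed that in characteristic $p$, a very general hypersurface of degree $d\geq 2n-1$ in $\PP^n$ has no rational curves. We show that there is an absolute constant $A$ such that, over any algebraically closed field, a \emph{Zariski general} hypersurface of degree $d\geq An\log n$ is algebraically hyperbolic. The bound is independent of the characteristic and is optimal up to a factor $O(\log n)$. In particular, in these degrees most hypersurfaces over a large finite field contain no rational or elliptic curves.
\end{abstract}

\section{Introduction}

A projective variety $X\subset\PP^n$ is \emph{algebraically hyperbolic} if there is an $\epsilon>0$ such that every integral curve $\Gamma\subset X$ of geometric genus $g$ satisfies
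\[2g-2\geq\epsilon\deg\Gamma.\]
Over the complex numbers, a very general hypersurface of degree $d\geq\max(5,2n-2)$ has this property. This is the outcome of work of Clemens \cite{Cl}, Ein \cite{E}, Voisin \cite{V} and many others, completed by Lou and Zhao \cite{LZ}. In any characteristic, hypersurfaces of degree at most $2n-3$ contain lines.

The complex proofs deform the curve along with the hypersurface and apply generic smoothness, which fails in characteristic $p$. The failure has real consequences. For instance, a product $C_1\times C_2$ of curves is never algebraically hyperbolic in characteristic $p$: take general curves of a fixed very ample numerical type in $C_1\times C_2^{(1/q)}$, apply the $q$th power Frobenius to the second factor, and let $q$ grow.

For rational curves, Riedl and Woolf \cite{RW} got around inseparability by using the coniveau filtration. They proved that there are none on a very general hypersurface of degree $d\geq 2n-1$. Their theorem does not address curves of positive genus. Since it discards countably many subvarieties of the parameter space, it also produces no hypersurface over $\overline{\FFF}_p$.

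Our main result treats all curves at once, on a Zariski open set.

\begin{theorem}\label{main}
There is an absolute constant $A$ with the following property. Let $n\geq3$ and $d\geq An\log n$. Over any algebraically closed field, all hypersurfaces in some nonempty Zariski open subset of the space of degree $d$ hypersurfaces in $\PP^n$ are algebraically hyperbolic, with a common $\epsilon$.
\end{theorem}

As $d$ grows, the exceptional set becomes smaller.

\begin{theorem}\label{codim}
Let $N\geq n\geq3$ and $d\geq AN\log N$. The Zariski closure of the set of degree $d$ hypersurfaces in $\PP^n$ that are not algebraically hyperbolic has codimension at least $N-n+1$.
\end{theorem}

Over finite fields we obtain the following.

\begin{corollary}\label{finite}
Fix a prime $p$, $n\geq 3$ and $d\geq An\log n$, and let $q$ run over the powers of $p$. A proportion $1-O(1/q)$ of the degree $d$ hypersurfaces $X\subset\PP^n_{\FFF_q}$ have both of these properties.
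\begin{enumerate}
\item[(a)] $X_{\overline{\FFF}_q}$ is smooth and contains no curve of geometric genus $0$ or $1$.
\item[(b)] For every function field $K$ in one variable with constant field $\FFF_q$, the set $X(K)$ is a finite union of orbits of the $q$th power Frobenius.
\end{enumerate}
\end{corollary}

The closest earlier results for Zariski general hypersurfaces are in characteristic zero. Kobayashi hyperbolicity in large degree, which implies algebraic hyperbolicity, is due to Siu \cite{S} and Brotbek \cite{B}. Polynomial degree bounds are due to B\'erczi and Kirwan \cite{BK} and to Cadorel \cite{Ca1}. The recent preprint \cite{KHC} reaches $d\geq2n-2$ for almost every complex hypersurface in the sense of measure. In arbitrary characteristic, Xie \cite{X} proved ampleness of the cotangent bundle for general complete intersections of large degree whose codimension is at least their dimension. Cadorel \cite{Ca2} studies the existence of Hasse--Schmidt jet differentials. We do not reach the range $d\geq 2n-2$ or remove the logarithm, and our constant $A$ is very large.

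The proof follows the outline of Siu's strategy \cite{S,DMR}: construct a polynomial in the jets with values in a negative line bundle, and differentiate it in directions that move the hypersurface. We make two changes. First, we enlarge the jet space by many auxiliary variables that enter its equations linearly. Determinants then supply sections whose negativity is within two percent of the cost of differentiating them with the hypersurface held fixed. Second, we do not use global vector fields. We choose the directions separately for each curve, and show that moving the hypersurface saves about five percent of that cost. This saving comes from the theorems of Macaulay and Gotzmann, which are unaffected by inseparability.

Our use of those theorems is in the spirit of Green's work on Noether--Lefschetz loci \cite{G}, and a lower bound for the height of a moving linear space also appears in \cite{KHC}. Estimating jet bundles by probability on a simplex is an idea of Demailly \cite{D}. The weighted order of vanishing in Section \ref{sec:proof} is the index familiar from Roth's theorem.

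Throughout, $\Bbbk$ is an algebraically closed field, $n\geq 3$, and $S=\Bbbk[X_0,\dots,X_n]$.

\section{Preliminaries on Hilbert functions and jets}

In this section we collect three basic facts. The letter $C$ always denotes a smooth connected projective curve, with genus $g$ and function field $K$. The degree of a coherent sheaf $\cT$ on $C$ is $\chi(\cT)-(1-g)\rk\cT$. It is the length if $\cT$ is torsion, and it is nonnegative if $\cT$ is globally generated.

A morphism $f:C\to\PP^n$ is \emph{separable} if $df$ is not identically zero. We write $L=f^*\OO(1)$ and $e=\deg L$, and we let $x=(x_0,\dots,x_n)\in H^0(L)^{n+1}$ be the coordinates of $f$. When convenient we fix a rational trivialization of $L$ and regard sections as elements of $K$.

\begin{lemma}[Macaulay, Gotzmann]\label{macaulay}
Let $I$ be a homogeneous ideal in a polynomial ring over a field, let $h$ be the Hilbert function of the quotient, and let $m\geq1$.
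\begin{enumerate}
\item[(a)] If $h(m)\leq m$, then $h$ is nonincreasing from $m$ on.
\item[(b)] If $h(m)<\binom{m+2}{2}$, then $h(m+j)\leq(1+2j/m)h(m)$ for all $j\geq0$.
\item[(c)] If $I$ is generated in degree $m$ and $h(m)=h(m+1)\leq m$, then $h$ is constant from $m$ on.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h(m)=\sum_{i=1}^m\binom{a_i}{i}$ with $a_m>\dots>a_1\geq0$. Macaulay's theorem \cite[Theorem 4.2.10]{BH} gives $h(m+j)\leq\sum_i\binom{a_i+j}{i+j}$. In case (a) we have $a_i\leq i$ for all $i$, so no term grows. In case (b) we have $a_i\leq i+1$. If equality holds for $u$ indices, these are the top $u$ indices, so $h(m)\geq um/2$ and $h(m+j)\leq h(m)+uj$. Part (c) is a case of Gotzmann's persistence theorem \cite[Theorem 4.3.3]{BH}.
\end{proof}

\begin{lemma}\label{lowdegree}
If $d>4n+4$, a general hypersurface of degree $d$ contains no curve of degree at most $d/2$, even after extension of the ground field.
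\end{lemma}

\begin{proof}
Chow varieties are proper, so it suffices to treat the form $F$ whose coefficients are independent transcendentals, over an algebraically closed field containing them. Suppose $F$ vanishes on an integral curve $\Gamma$ of degree $\delta\leq d/2$. A general projection defined over $\Bbbk$ maps $\Gamma$ birationally onto a plane curve of degree $\delta$. Hence $\Gamma$ imposes at least $\delta d-\delta(\delta-3)/2$ conditions on forms of degree $d$.

The curve $\Gamma$ is determined by the plane curve and by $n+1$ sections of a line bundle of degree $\delta$ on its normalization. So it is defined over a field of transcendence degree at most $\delta(\delta+3)/2+(n+1)(\delta+1)$ over $\Bbbk$. The number of conditions exceeds this by at least $\delta(d-\delta-2n-2)>0$. This contradicts the independence of the coefficients of $F$.
\end{proof}

The next lemma gives a Taylor expansion of $f$ whose poles are bounded in terms of the genus.

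\begin{lemma}\label{jets}
Let $f:C\to\PP^n$ be a morphism and let $k\geq2$. There are an effective divisor $B$ with $\deg B\leq2k^3(g+1)$ and vectors $z_1,\dots,z_{k-1}\in H^0(L(B))^{n+1}$ such that $x(t)=x+z_1t+\dots+z_{k-1}t^{k-1}$ has the following properties.
\begin{enumerate}
\item[(a)] If a form $F$ vanishes on $f(C)$, then $F(x(t))\equiv0 \pmod{t^k}$.
\item[(b)] If $\ell$ is a linear form and $\ell(x)$ has a simple zero at $v\notin B$, then $\OO_v[t]/(t^k,\ell(x(t)))\cong\OO_v/\mm_v^k$ as $\OO_v$-algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cI$ be the ideal of the diagonal in $C\times C$. View $\cP=\OO_{C\times C}/\cI^k$ as an $\OO_C$-algebra through the first projection. Both $\cP$ and $\cP'=\cP\otimes(L\boxtimes L^{-1})$ are filtered with quotients $\omega_C^j$, $0\leq j<k$. Let $B_0$ be an effective divisor of degree $2k$. Then $H^1(\omega_C^j(B_0))=0$ for $1\leq j<k$. So $1$ lifts to a section $\phi$ of $\cP'(B_0)$, and a nonzero section $\omega$ of $\omega_C(B_0)$ lifts to a section $t$ of $\cI\cP(B_0)$.

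The powers of $t$ define a triangular map $\bigoplus_{j<k}\OO(-jB_0)\to\cP$. Its determinant vanishes on $B_1$, where $B_1$ is $\binom k2$ times the zero divisor of $\omega$. Thus $\cP\subset\bigoplus_j\OO(B_1)t^j$, and $\cP=\OO[t]/(t^k)$ away from $B=B_0+B_1$. We have $\deg B=2k+k(k-1)(g-1+k)\leq2k^3(g+1)$.

Put $x(t)=\phi\cdot\mathrm{pr}_2^*x$. Then (a) is clear. In (b), $\phi$ is a unit at $v$, so the ring in question is the restriction of $\cP$ to $C\times\{v\}$. This is $\OO_v/\mm_v^k$.
\end{proof}

\section{Forms evaluated on the jets of a curve}

In this section we prove the estimate that makes it profitable to move the hypersurface. Fix $f$ and $x(t)$ as in Lemma \ref{jets}, and let $W_m$ be the image of the $\Bbbk$-linear map
\begin{equation}\label{eval}
S_m\otimes H^0(L)\longrightarrow K[t]/(t^k),\qquad P\otimes h\longmapsto hP(x(t)).
\end{equation}
The space $W_d$ lies in $H^0(L^{d+1}(kB))^{k}$, which has dimension about $kde$ when $e$ is large compared to $g$. We show that it fills a fixed proportion of this space.

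\begin{proposition}\label{fraction}
Let $24\leq k\leq d/10$. Let $X=V(F)$ be a hypersurface of degree $d$ with no curve of degree at most $d/2$. If $f:C\to X$ is separable and $e\geq g\dim S_d$, then
\[\dim_\Bbbk W_d\geq kde/20.\]
\end{proposition}

The proof needs a version of Macaulay's bound for degrees of sheaves.

\begin{lemma}\label{growth}
Let $\cN=\bigoplus\cN_j$ be the quotient of $S\otimes\OO_C$ by an ideal generated in degree $m\geq1$. Suppose that $\rk\cN_m=\rk\cN_{m+1}=\delta\leq m/5$, and that $\cN_m$ is locally generated by fewer than $\binom{m+2}2$ elements. Then the ideal defines a scheme $Z\subset\PP^n_K$ of length $\delta$, the generic fiber of $\cN_j$ is $H^0(\OO_Z(j))$ for $j\geq m$, and
\[\deg\cN_{m+j}\leq6\deg\cN_m\qquad(0\leq j\leq2m).\]
\end{lemma}

\begin{proof}
The statements about $Z$ follow from Lemma \ref{macaulay}(c), because a scheme of length $\delta$ imposes independent conditions on forms of degree at least $\delta-1$.

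We will use the following observation twice. Let $\cB$ be a graded quotient of $S\otimes\OO_v$, and let $\pi$ be a uniformizer at $v$. Each $\pi^i\cB/\pi^{i+1}\cB$ is a quotient of $S$. Call its Hilbert function $h_i$. Then $h_i(j)$ lies between the rank of $\cB_j$ and its minimal number of generators, and the torsion of $\cB_j$ has length $\sum_{i\geq0}(h_i(j)-\rk\cB_j)$.

First apply this to the stalks of $\cN$. If $h_i(m)\leq m$, then $h_i(m+j)\leq h_i(m)$. If $h_i(m)>m\geq5\delta$, then Lemma \ref{macaulay}(b) gives, for $j\leq 2m$,
\[h_i(m+j)-\delta\leq h_i(m)-\delta+4h_i(m)\leq6(h_i(m)-\delta).\]
So the torsion of $\cN_{m+j}$ is at most six times as long as that of $\cN_m$.

Next let $\cZ_j$ be the image of $S_j\otimes\OO_C$ in the constant sheaf $H^0(\OO_Z(j))$. It is a globally generated bundle. It has rank $\delta$ for $j\geq\delta$, and it is $\cN_j$ modulo torsion for $j\geq m$. Choose $\ell'\in S_1$ vanishing at no point of $Z$. For $j>\delta$, the difference $\deg\cZ_j-\deg\cZ_{j-1}$ is the length of $(\cZ/\ell'\cZ)_j$. Apply the observation to the stalks of $\cZ/\ell'\cZ$. Here $h_i(j)\leq\delta<j$, so by Lemma \ref{macaulay}(a) these differences are nonincreasing. Since $\deg\cZ_\delta\geq0$, we get
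\[\deg\cZ_{m+j}\leq\Bigl(1+\frac{j}{m-\delta}\Bigr)\deg\cZ_m\leq6\deg\cZ_m.\]
Adding the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fraction}]
Write $w_m=\dim W_m$, and suppose that $w_d<kde/20\leq d^2e/200$. If $\ell\in S_1$ and $\ell(x)\neq0$, then multiplication by $\ell(x(t))$ embeds $W_{m-1}$ in $W_m$. In particular $w_m$ is nondecreasing.

Let $J_m\subset S_m\otimes K$ be the $K$-span of the kernel of \eqref{eval}. These spaces form an ideal whose elements vanish at $x(t)$ modulo $t^k$. Put
\[\cJ_m=J_m\cap(S_m\otimes\OO_C),\qquad\cE_m=(S_m\otimes\OO_C)/\cJ_m,\qquad\cT_m=\cE_m/\ell\cE_{m-1},\]
and let $\delta_m=\rk\cT_m$.

Suppose that $m\leq d$ and that $\cT=(S_m\otimes\OO_C)/\cJ$, where $\cJ\otimes L$ is generically generated by global sections. Then $h^1(\cJ\otimes L)\leq g\rk\cJ$. So the image of $S_m\otimes H^0(L)$ in $H^0(\cT\otimes L)$ has dimension at least
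\[\chi(\cT\otimes L)-g\rk\cJ\geq\deg\cT+e\rk\cT-g\dim S_m\geq\deg\cT+e(\rk\cT-1).\]
For $\cT=\cE_m$ this image is a quotient of $W_m$. For $\cT=\cT_m$ it is a quotient of $W_m/\ell(x(t))W_{m-1}$. Therefore
\begin{equation}\label{two}
w_m\geq e(\rk\cE_m-1),\qquad w_m-w_{m-1}\geq\deg\cT_m+e(\delta_m-1).
\end{equation}

The first inequality gives $\rk\cE_m\leq d^2/100$ for $m\leq d$. Let $d/2\leq m\leq d$. By Lemma \ref{macaulay}(b), the scheme $V(J_m)\subset\PP^n_K$ has dimension at most one, and any curve in it has degree at most $2\rk\cE_m/m\leq d/25$. So $V(J_m)\cap X_K$ is finite. We now choose $\ell\in S_1$ general. It then vanishes nowhere on these finite sets. As $f$ is separable, $\ell(x)$ also has $e$ distinct zeros, none of them in $B$.

There are at least $d/5$ integers in $(d/4,d/2]$. By \eqref{two} and the bound on $w_d$, one of them has $\delta_m\leq d/10$. By Lemma \ref{macaulay}(a), the sequence $\delta_m$ is nonincreasing from there on. Hence at least $2d/5$ integers $m\in[d/2,d]$ satisfy $\delta_m=\delta_{m+1}\leq d/10$. We claim that for each of them
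\begin{equation}\label{claim}
\deg\cT_m\geq ke/6.
\end{equation}
Given this, \eqref{two} yields $w_d\geq\frac{2d}5(\frac k6-1)e\geq kde/20$, a contradiction.

To prove \eqref{claim}, let $\cN$ be the quotient of $S\otimes\OO_C$ by the ideal generated by $\cJ_m+\ell S_{m-1}\otimes\OO_C$. Then $\cN_m=\cT_m$ is a quotient of $\cE_m$. Also $\delta_{m+1}\leq\rk\cN_{m+1}\leq\delta_m$, by Lemma \ref{macaulay}(a). So Lemma \ref{growth} applies. Its scheme $Z$ is disjoint from $X_K$ by the choice of $\ell$. Thus multiplication by $F$ is a map $\cN_m\to\cN_{m+d}$ with torsion cokernel. The image is globally generated, so
\[\operatorname{length}(\cN_{m+d}/F\cN_m)\leq\deg\cN_{m+d}\leq6\deg\cT_m.\]
Let $v$ be a zero of $\ell(x)$. Evaluation at $x(t)$ gives an algebra map
\[S\otimes\OO_v\longrightarrow\OO_v[t]/(t^k,\ell(x(t)))\cong\OO_v/\mm_v^k.\]
It kills $\cJ_m$, $\ell$ and $F$. It is surjective in each degree, since some $x_i$ is a unit at $v$. So the cokernel has length at least $k$ at each of $e$ points, which proves \eqref{claim}.
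\end{proof}

\section{Existence of auxiliary sections}

In this section we construct the functions that we will differentiate. There are three steps. We define an enlarged jet space and a vector bundle of polynomial functions on it. We then show that most of these polynomials lie in a high power of an ideal of minors. Finally, we use the positivity of the minors to bound $H^1$.

\subsection{The enlarged jet space}

Set
\[c=2\cdot10^9,\qquad r=\lceil d/c\rceil+n-1,\qquad k=10^8r.\]
If $d\geq An\log n$, then $d/(n\log d)\geq A/(2+\log A)$. So we can fix an absolute constant $A$ such that $d\geq An\log n$ implies
\begin{gather}
r+n+1\leq1.001\,d/c,\label{N1}\\
(c+2)(n+1)(1+\log k)<r,\label{N2}\\
2k^{n+1}\exp(-r/4)\,\bigl(3d(c+2)\bigr)^n<1/100.\label{N3}
\end{gather}
We assume these from now on. Note that $d\leq cr$, $24\leq k\leq d/10$, $c+k\leq d$ and $d>4n+4$.

Let $G_0,\dots,G_r\in S_d$ be the monomials
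\[X_0^{d-d_\nu}X_1^{d_\nu}\quad\bigl(d_\nu=\min(c\nu,d),\ 0\leq\nu\leq\lceil d/c\rceil\bigr),\qquad X_2^d,\dots,X_n^d.\]
They have no common zero, and $G_0=X_0^d$.

Introduce variables $Z_{ij}$ for $0\leq i\leq n$, $1\leq j<k$, and $Y_{\nu j}$ for $0\leq\nu\leq r$, $0\leq j<k$. For $P\in S_d$, let $P^{[j]}$ be the coefficient of $t^j$ after substituting $X_i+\sum_lZ_{il}t^l$ for each $X_i$ in $P$. Let
\[\cV\subset S_d\times(\mathbb A^{n+1}\setminus0)\times\mathbb A^{(n+1)(k-1)}\times\mathbb A^{(r+1)k}\]
be defined by
\begin{equation}\label{equations}
P^{[j]}(X,Z)+\sum_{\nu=0}^rG_\nu(X)Y_{\nu j}=0\qquad(0\leq j<k).
\end{equation}
Where $G_\nu\neq0$ we can solve for the $Y_{\nu j}$, and the remaining variables are coordinates on $\cV$. We call this \emph{chart $\nu$}. The group $\mathbb G_m$ acts on $\cV$ by scaling the $X_i$ and $Z_{ij}$.

Give $Z_{ij}$ \emph{size} $j$ and $Y_{\nu j}$ size $k$. The polynomial $P^{[j]}$ has size $j<k$. So the size of a polynomial in $Y$ and $Z$, and its degree in $Y$, do not depend on the chart. For $M$ divisible by $100d(c+2)$, put
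\[a=0.98\,cM,\qquad s=0.99\,cM/d,\qquad\tau=M/(c+2).\]
Let $\cA$ be the vector bundle on $S_d\times\PP^n$ whose local sections are the functions on $\cV$ of size at most $kM$ that are homogeneous of degree $-a$ for $\mathbb G_m$. Write $\cA_F$ for its restriction to $\{F\}\times\PP^n$.

\begin{proposition}\label{sections}
The following holds for all large $M$. For every $F\in S_d$, every field extension $K/\Bbbk$ and every $x\in\PP^n(K)$, the image of
\[H^0(\PP^n,\cA_F)\otimes K\longrightarrow\cA_F\otimes\OO_{\PP^n_K}/\mm_x^\tau\]
has dimension at least $0.99$ times that of the target.
\end{proposition}

\subsection{Counting monomials}

A \emph{diagonal} of an $r\times k$ matrix is a set of positions $(1,u_1),\dots,(r,u_r)$ with $u_1<\dots<u_r$. We identify it with its $0$--$1$ matrix. Each sequence $0=j_0<j_1<\dots<j_r=k+1$ defines a \emph{cut}, namely the set of $k-r+1$ positions $(i,j)$ with $j_{i-1}<j<j_i$. The next lemma is a case of the max-flow min-cut theorem.

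\begin{lemma}\label{cuts}
Let $\beta$ be an $r\times k$ matrix of nonnegative integers whose sum over every cut is at least $s$. Then $\beta$ is entrywise at least a sum of $s$ diagonals.
\end{lemma}

\begin{proof}
Let $s\geq1$. Put $u_0=0$, and let $u_i$ be the least $j>u_{i-1}$ with $\beta_{ij}>0$. By induction on $i$, this exists and is at most $k-r+i$. To see this, use the cut with $j_h=u_h$ for $h<i$ and $j_h=k-r+h+1$ for $h\geq i$. Its nonzero entries all lie in row $i$.

Subtract this diagonal. By induction on $s$, it suffices to show that each cut $(j_h)$ still has sum at least $s-1$. Suppose the cut meets the diagonal, and let $i$ be the last row where it does. Replace $j_h$ by $u_h$ for $h<i$. The nonzero entries of $\beta$ in the new cut all lie in the old cut, and only one of them is on the diagonal. Their sum is at least $s$, which gives the claim.
\end{proof}

Let $\Lambda$ be the set of pairs $(\alpha,\beta)$ of nonnegative integer matrices, of shapes $(n+1)\times(k-1)$ and $r\times k$, such that
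\[\sum_{i,j}j\alpha_{ij}+k|\beta|\leq kM.\]
Here $|\cdot|$ is the sum of the entries. Thus $\#\Lambda=\rk\cA$. Call a pair \emph{good} if $|\alpha|\leq M$ and $\beta$ is entrywise at least a sum of $s$ diagonals, and \emph{bad} otherwise.

\begin{lemma}\label{count}
For large $M$, the average of $|\alpha|$ over $\Lambda$ is at most $\tau$, and the proportion of bad pairs is at most $2k^{n+1}\exp(-r/4)$.
\end{lemma}

\begin{proof}
Let $N=rk+(n+1)(k-1)+1$, so that $rk\leq N\leq k(r+n+1)$. As $M\to\infty$, the points $(j\alpha_{ij}/kM,\ \beta_{ij}/M)$ become uniformly distributed in the simplex of nonnegative vectors with sum at most one. Each coordinate on this simplex has mean $1/N$. So the average of $|\alpha|/M$ tends to a limit that is at most $(n+1)(1+\log k)/r$. The first claim follows from \eqref{N2}.

A uniform point of the simplex can be written as $(\mathsf a_{ij}/\Sigma,\ \mathsf b_{ij}/\Sigma)$. Here the $\mathsf a_{ij}$, the $\mathsf b_{ij}$ and one further variable are independent exponential random variables of mean one, and $\Sigma$ is the sum of all $N$ of them. By Chernoff's bound, a sum of $l$ such variables differs from $l$ by more than $l/1000$ with probability at most $2\exp(-l/(4\cdot10^6))$. For $l\geq k-r$ this is at most $2\exp(-24r)$. The number of cuts is $\binom k{r-1}\leq(3\cdot10^8)^r\leq\exp(20r)$.

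So outside an event of probability at most $\exp(-r)$, the sum $\Sigma$ and all cut sums of $\mathsf b$ are within a thousandth of their means. By \eqref{N1}, every cut sum of $\beta/M$ is then at least
\[\frac{0.999\,(k-r)}{1.001\,k(r+n+1)}>0.99\,\frac cd=\frac sM.\]
Outside the same event we have $\Sigma\geq rk/2$, so that $|\alpha|/M\leq\frac2r\sum\mathsf a_{ij}/j$. By Markov's inequality applied to $\exp(\frac12\sum\mathsf a_{ij}/j)$,
\[\Pr\Bigl(\sum\mathsf a_{ij}/j\geq r/2\Bigr)\leq\exp(-r/4)\prod_{j=1}^{k-1}\Bigl(\frac{2j}{2j-1}\Bigr)^{n+1}\leq k^{n+1}\exp(-r/4).\]
The second claim now follows from Lemma \ref{cuts}.
\end{proof}

\subsection{Positivity of the minors}

Let $\cQ$ be the cokernel of $(G_0,\dots,G_r):\OO_{\PP^n}(-d)\to\OO_{\PP^n}^{r+1}$. It is a globally generated bundle of rank $r$ with determinant $\OO(d)$. Let $\cR=\Sym(\cQ^{\oplus k})$. In a local frame, $\cR$ is the polynomial algebra on the entries of an $r\times k$ matrix. Each maximal minor is a globally defined map $\OO(d)\to\cR_r$. Let $\cD\subset\cR$ be the ideal they generate. The graded pieces of $\cD^s$ and of $\cR/\cD^s$ are locally free.

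\begin{lemma}\label{serre}
There is an $m_0\geq 0$ such that, for all integers $b,s,\tau\geq0$, all $K/\Bbbk$ and all $x\in\PP^n(K)$,
\[H^i\bigl(\PP^n_K,(\cD^s)_b(m)\otimes\mm_x^\tau\bigr)=0\qquad\text{for }i>0\text{ and }m\geq m_0+\tau-sd.\]
\end{lemma}

\begin{proof}
Let $\cI$ be the ideal of the diagonal in $\PP^n\times\PP^n$. The algebra
\[\bigoplus_{b,s,\tau}\mathrm{pr}_1^*\bigl((\cD^s)_b(-sd)\bigr)\otimes\cI^\tau(\tau,\tau)\]
is generated by finitely many global sections. It is therefore the pushforward of a coherent sheaf on $\PP^n\times\PP^n\times\mathbb A^l$ for some $l$. Apply Serre vanishing to the projection that forgets the first factor. We obtain one $m_0$ such that, for $m'\geq m_0$, the twist of every summand by $\OO(m',0)$ has no higher direct images under $\mathrm{pr}_2$. The summands and the sheaves $\OO/\cI^\tau$ are flat over the second factor. The lemma follows by cohomology and base change.
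\end{proof}

\begin{proof}[Proof of Proposition \ref{sections}]
Let $l=\binom{\tau+n-1}n$ be the length of $\OO/\mm_x^\tau$. It suffices to show that $h^1(\cA_F\otimes\mm_x^\tau)\leq l\cdot\#\Lambda/100$.

Filter $\cA_F$ by degree in $Y$. The associated graded bundle is the sum of the bundles $\cR_b(-a')$, with $a'=a+|\alpha|$, over all $(\alpha,b)$ such that $\sum j\alpha_{ij}+kb\leq kM$. Note that $b\leq M$ and $a'\leq(c+k)M\leq dM$. For each summand put
\[\cE=(\cR/\cD^s)_b\ \text{ if }|\alpha|\leq M,\qquad\cE=\cR_b\ \text{ otherwise}.\]
If $|\alpha|\leq M$, then $sd-a'-\tau\geq(c/100-2)M\geq m_0$ for large $M$. So in both cases, using Lemma \ref{serre} in the first,
\[h^1(\cR_b(-a')\otimes\mm_x^\tau)\leq h^1(\cE(-a')\otimes\mm_x^\tau)\leq l\rk\cE+h^1(\cE(-a')).\]

Lemma \ref{serre} also gives $H^1(\cE(m_0))=0$. If $H$ is a hypersurface of degree $a'+m_0$, it follows that
\[h^1(\cE(-a'))\leq h^0(\cE(m_0)|_H)\leq h^0(\cE(a'+2m_0)|_H)\leq h^0(\cE(a'+2m_0)).\]
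On a line, $\cQ$ splits into line bundles of degrees between $0$ and $d$. In the corresponding frames $\cE$ has a basis of monomials, so it splits into line bundles of degree at most $bd\leq dM$. Filtering sections by their order of vanishing along the line, we get
\[h^0(\cE(a'+2m_0))\leq\binom{2dM+2m_0+n}n\rk\cE.\]
For large $M$, each summand therefore contributes at most $(3d(c+2))^n\,l\rk\cE$ to $h^1$.

In the lexicographic order, the leading monomials of the maximal minors are the diagonals. So $(\cR/\cD^s)_b$ is locally spanned by the monomials that are not divisible by a product of $s$ diagonals. Hence the sum of the ranks of all the $\cE$ is at most the number of bad pairs in $\Lambda$. Lemma \ref{count} and \eqref{N3} finish the proof.
\end{proof}

\section{Hyperbolicity of general hypersurfaces}\label{sec:proof}

Fix $M$ so large that Proposition \ref{sections} and Lemma \ref{count} hold. Choose a nonempty affine open set $U\subset S_d$ such that for each $F\in U$:
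\begin{itemize}
\item $V(F)$ is smooth and contains no curve of degree at most $d/2$;
\item the restriction map $H^0(U\times\PP^n,\cA)\to H^0(\PP^n,\cA_F)$ is surjective.
\end{itemize}
This is possible by Lemma \ref{lowdegree} and by cohomology and base change. The results of the introduction will follow from the next theorem.

\begin{theorem}\label{height}
Let $N_0=\max(\dim S_d,\,2k^4M)$. If $F\in U$ and $f:C\to V(F)$ is separable, then $e\leq N_0(g+1)$.
\end{theorem}

\subsection{Vanishing along a curve of large degree}

Suppose that $e>N_0(g+1)$. Apply a general element of $\GL_{n+1}$ to both $F$ and $f$. Then $F$ is still in $U$, and $x_0,x_1$ are nonzero sections with no common zero. Take $B$ and $x(t)$ from Lemma \ref{jets}. We have
\[e>2g,\qquad e>g\dim S_d,\qquad e>kM\deg B.\]
By Lemma \ref{jets}(a), $(P,X,Z,Y)=(F,x,z,0)$ is a $K$-point of $\cV$.

When $X=x$ and $Z=z$ are held fixed, the equations \eqref{equations} are linear in $(P,Y)$. They define a vector bundle $\cK$ on $C$:
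\begin{equation}\label{kernel}
0\to\cK\to(S_d\otimes\OO_C)\oplus\OO_C(kB)^{(r+1)k}\to L^d(kB)^{k}\to0.
\end{equation}

\begin{lemma}\label{basis}
The generic fiber $\cK_K$ has a basis of sections $v_i\in H^0(\cK\otimes L^{\rho_i})$, with integers $1\leq\rho_1\leq\rho_2\leq\dots\leq c+1$, such that the average of any $rk$ of the $\rho_i$ is at most $0.95c+6$.
\end{lemma}

\begin{proof}
On $\PP^1$, the syzygy bundle of the monomials $X_0^{d-d_\nu}X_1^{d_\nu}$ is $\bigoplus_\nu\OO(d_{\nu-1}-d_\nu)$. Since $x_0$ and $x_1$ have no common zero, $\cK$ has a filtration whose quotients are $\OO_C$ or $L^{-j}(kB)$ with $0\leq j\leq c$. So its Harder--Narasimhan slopes $\mu_1\geq\mu_2\geq\cdots$, listed with multiplicity, are at least $-ce$.

Put $\rho_i=1+\max(0,\lceil-\mu_i/e\rceil)$. The step of the Harder--Narasimhan filtration with least slope $\mu_i$ has all slopes at least $e>2g$ after twisting by $L^{\rho_i}$. This twist is therefore globally generated, which gives the basis.

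We have $H^1(L)=H^1(L(kB))=0$. So \eqref{kernel} and Proposition \ref{fraction} give
\[h^1(\cK\otimes L)\leq k\,h^0(L^{d+1}(kB))-\dim W_d\leq k(d+2)e-kde/20.\]
Write $u_+=\max(u,0)$. Riemann--Roch, applied to the Harder--Narasimhan quotient with slopes less than $-2e$, gives
\[h^1(\cK\otimes L)\geq\sum_i(-\mu_i-2e)_+\geq e\sum_i(\rho_i-4)_+.\]
So any $rk$ of the $\rho_i$ have sum at most $4rk+0.95kd+2k\leq rk(0.95c+6)$.
\end{proof}

Write $v_i=(P_i,y_i)$. Introduce formal variables $\lambda_i$, $\zeta=(\zeta_{ij})$ and $\xi=(0,\xi_1,\dots,\xi_n)$. Let $\nu$ be an index with $G_\nu(x)\neq0$. Given $\sigma\in H^0(U\times\PP^n,\cA)$, define $\sigma_\nu\in K[[\xi,\zeta,\lambda]]$ by writing $\sigma$ in chart $\nu$ and substituting
\[P=F+\sum_i\lambda_iP_i,\quad X=x+\xi,\quad Z=z+\zeta,\quad Y_{\nu'j}=\sum_i\lambda_i(y_i)_{\nu'j}\quad(\nu'\neq\nu).\]
Give $\lambda_i$ \emph{weight} $\rho_i$, and give every $\xi_i$ and $\zeta_{ij}$ weight $c+2$.

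\begin{lemma}\label{index}
Every monomial occurring in $\sigma_0$ has weight at least $a$.
\end{lemma}

\begin{proof}
For each $\nu$, the substitution gives formal coordinates on the slice $X_0=x_0$ of $\cV_K$ at $(F,x,z,0)$. Where $\xi=\zeta=0$, it is the map $(P,Y)=(F,0)+\sum\lambda_iv_i$, which does not depend on $\nu$. So the change of coordinates between two charts fixes $\xi$ and $\zeta$, and changes each $\lambda_i$ by an element of the ideal $(\xi,\zeta)$. Such an element has weight at least $c+2>\rho_i$. Hence all the series $\sigma_\nu$ have the same part of lowest weight.

Let $\xi^\gamma\zeta^\alpha\lambda^\beta$ occur in this part, with coefficient $b\neq0$. A change of the trivialization of $L$ multiplies $x$ and $z$ by some $h\in K^*$, and $v_i$ by $h^{\rho_i}$. By homogeneity it multiplies $b$ by $h^u$, where
\[u=\sum_i\rho_i\beta_i-a-|\gamma|-|\alpha|.\]
So $b$ is a nonzero rational section of $L^u$.

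We bound its poles at a point $v\in C$. Trivialize $L$ near $v$, and compute $b$ in a chart $\nu$ for which $G_\nu(x)$ is a unit at $v$. In this chart $\sigma$ is a polynomial in $Y$ and $Z$ of size at most $kM$. Its coefficients are regular functions on $U\times\{G_\nu\neq0\}$. Since $x$ and the $P_i$ are regular at $v$, these coefficients become elements of $\OO_v[[\xi,\lambda]]$. Each factor $Z_{ij}$ contributes poles bounded by $B$, and each factor $Y_{\nu'j}$ contributes poles bounded by $kB$. Therefore $b\in H^0(L^u(kMB))$.

It follows that $ue+kM\deg B\geq0$. As $u$ is an integer and $e>kM\deg B$, we get $u\geq0$. So the lowest weight is at least $\sum\rho_i\beta_i\geq a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
We keep the assumption $e>N_0(g+1)$ and restrict to $P=F$. Let $T\subset\cK_K$ be the subspace of vectors whose $S_d$-component is zero. It has dimension $rk$, and the $Y_{\nu j}$ with $\nu\neq0$ are linear coordinates on it.

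By Gaussian elimination, $T$ has a basis whose $l$th vector lies in $v_{i_l}+\operatorname{span}(v_i:i<i_l)$, for distinct indices $i_1,\dots,i_{rk}$. Let $\eta_l$ be the dual coordinates, and give $\eta_l$ weight $\rho_{i_l}$. The restriction of $\lambda_i$ to $T$ involves only variables $\eta_l$ of weight at least $\rho_i$. Every section of $\cA_F$ extends over $U$. So by Lemma \ref{index}, the expansion of every section of $\cA_F$ in $\xi,\zeta,\eta$ involves only monomials of weight at least $a$.

Translation in $Z$ and linear changes of the $Y$ preserve the polynomials of size at most $kM$. So the target in Proposition \ref{sections}, at the point $x\in\PP^n(K)$, has the basis
\[\xi^\gamma\zeta^\alpha\eta^\beta,\qquad|\gamma|<\tau,\quad(\alpha,\beta)\in\Lambda.\]
We estimate the average weight of these monomials. The variables $\xi$ contribute at most $(c+2)\tau=M$. By Lemma \ref{count}, so do the variables $\zeta$. By symmetry all $rk$ entries of $\beta$ have the same average, which is at most $M/(rk)$. By Lemma \ref{basis}, the variables $\eta$ therefore contribute at most $(0.95c+6)M$.

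The average weight is thus at most $(0.95c+8)M\leq0.96\,cM$. Hence the proportion of basis monomials of weight at least $a=0.98\,cM$ is at most $96/98<0.99$. This contradicts Proposition \ref{sections}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F\in U$, and let $f:C\to V(F)$ be the normalization of an integral curve. Suppose that $g\leq1$. Then some elliptic curve maps separably onto $C$. Composing with multiplication by large integers prime to the characteristic gives separable maps of genus one and unbounded degree. This contradicts Theorem \ref{height}. So $g\geq2$, and
\[2g-2\geq\tfrac23(g+1)\geq\frac{2}{3N_0}\,e.\qedhere\]
\end{proof}

The next argument is a variant of the technique of linear sections used in \cite{RW,RY}.

\begin{proof}[Proof of Theorem \ref{codim}]
Let $\Sigma_m$ be the Zariski closure of the set of degree $d$ forms on $\PP^m$ whose zero locus is not algebraically hyperbolic. By Theorem \ref{main}, $\Sigma_N$ has positive codimension. It suffices to show that, if $\Sigma_{m+1}$ has positive codimension, then $\Sigma_m$ has strictly larger codimension.

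Let $\pi$ be restriction of forms to $X_{m+1}=0$, and let $\Sigma'$ be a component of $\Sigma_m$. Then $\pi^{-1}(\Sigma')\subset\Sigma_{m+1}$. Suppose it were a component of $\Sigma_{m+1}$. It would then be invariant under the connected group $\GL_{m+2}$. It is invariant under adding multiples of $X_{m+1}$, so it would be invariant under adding multiples of any linear form. It would therefore be the whole space of forms, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Take $\Bbbk=\overline{\FFF}_p$. The complement of $U$ lies in a fixed hypersurface, so it contains a proportion $O(1/q)$ of the forms over $\FFF_q$. Let $X=V(F)$ with $F\in U$ defined over $\FFF_q$. Part (a) follows from Theorem \ref{main}.

For (b), let $K$ be the function field of a curve of genus $g$. There are finitely many constant points. Over $\Bbbk$, a nonconstant point of $X(K)$ factors as a Frobenius map of some degree $p^j$, followed by a separable map from a curve of genus $g$. If $p^j\geq q$, the point is the $q$th power Frobenius of a $K$-point of smaller degree. Otherwise its degree is at most $qN_0(g+1)$, by Theorem \ref{height}. There are only finitely many points of bounded degree in $\PP^n(K)$.
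\end{proof}

\end{document}
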